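# Hybrid orbits in arbitrary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. The strategy
3. Some preliminaries
4. Ramification at the bad places
5. Galois orbits of lattices
6. Lower bounds for Galois orbits
7. Isogenies between Galois conjugates
8. Proof of the main result

## 1. Introduction

In this article we prove a conjecture of Richard and Yafaev [RY1], the analogue for Shimura varieties of the Mordell–Lang conjecture. For a Shimura datum $(G,X)$ and $x\in X$, let $M_x$ be the Mumford–Tate group of $x$. Let $x_0$ be a point of a second Shimura datum. The *hybrid orbit* of $x_0$ in $\mathrm{Sh}_K(G,X)$ is the set of points $[x,g]$ for which some $\mathbb Q$-morphism $M_{x_0}^{\rm ad}\to M_x^{\rm ad}$ takes $x_0^{\rm ad}$ to $x^{\rm ad}$.

**Conjecture 1.1** (Richard–Yafaev). *The Zariski closure of a subset of a hybrid orbit is a finite union of weakly special subvarieties.*

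A hybrid orbit contains all special points, and the generalised Hecke orbit of each of its points. A weakly special subvariety that contains a special point is of Hodge type. So the conjecture contains both the André–Oort and the André–Pink–Zannier conjectures. It asks for more than their conjunction, because the centre of $M_x$ may vary while $M_x^{\rm ad}$ is nontrivial.

Edixhoven and Yafaev [EY, Thm. 1.2] treated curves containing infinitely many special points with isomorphic $\mathbb Q$-Hodge structures. The André–Oort conjecture has since been proved in general, the last steps being [BSY] and [PST]. Orr [O1] treated curves and isogeny classes in $\mathcal A_g$. Richard and Yafaev [RY2] proved the André–Pink–Zannier conjecture in abelian type, and in other types under a form of the Tate conjecture. The closest earlier result is their proof of Conjecture 1.1 in abelian type [RY3], extended to universal abelian varieties in [R]. It relies on Faltings's theorems on abelian varieties. We remove the restriction on the type.

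Let $\mathfrak m_x$ be the Lie algebra of $M_x^{\rm der}$, with the Hodge structure given by $x$. For a $\mathbb Q$-Hodge structure $H$, let $\Sigma(H)$ be the set of points $[x,g]$ such that $\mathfrak m_x$ is isomorphic to a sub-Hodge structure of $H$.

**Theorem 1.2.** *Let $(G,X)$ be any Shimura datum, $K\subset G(\mathbb A_f)$ a compact open subgroup and $H$ any $\mathbb Q$-Hodge structure. Let $Z$ be a closed irreducible subvariety of $\mathrm{Sh}_K(G,X)_{\mathbb C}$ in which $Z\cap\Sigma(H)$ is Zariski dense. Then $Z$ is weakly special. In particular, Conjecture 1.1 holds.*

Indeed, the hybrid orbit of $x_0$ lies in $\Sigma(\mathfrak m_{x_0})$. Compared with [EY], the variety $Z$ has any dimension, the points need not be special or even algebraic, and only the semisimple part of their Hodge structure is prescribed.

**Corollary 1.3.** *In every Shimura variety the following hold.*

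1. *An irreducible subvariety of codimension one in a Hodge generic weakly special subvariety satisfies the Zilber–Pink conjecture: it has finitely many optimal subvarieties.*
2. *The set $\Sigma(H)$ contains only finitely many points of bounded degree over a given finitely generated field.*

The first statement is deduced from Conjecture 1.1 in [RY1, §7]; see also [RY3, §1]. The second follows from Theorem 2.2 below.

The proof follows the Pila–Zannier strategy, with isogenies as the objects to be counted, as in [O1]. It uses no case of the Tate conjecture. We never bound the complexity of a point with respect to $x_0$. We compare the point only with its own Galois conjugates, which is close in spirit to [EY].

Section 6.2 adapts the argument of Faltings and Raynaud, as extended to Kato's heights of motives by Koshikawa [Kos], and uses the norms of [PST]. The reduction of a discriminant bound to the case of special points, as in Section 6.3, also occurs in [RY3]. We do not treat mixed Shimura varieties, and our constants are not made effective.

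## 2. The strategy

Theorem 1.2 is unaffected by changing $K$, by translating by an element of $G(\mathbb A_f)$, and by passing to $G^{\rm ad}$. So we take $G$ adjoint. Let $V=\mathrm{Lie}\,G$, with its Killing form, and let $V_x$ be the Hodge structure given by $x$. Fix a lattice $\Lambda\subset V$. Let $K$ be the group of elements of $G(\mathbb A_f)$ that preserve $\Lambda\otimes\hat{\mathbb Z}$ and act trivially on $\Lambda/3\Lambda$. Fix a component $X^+$ of $X$, and let $S$ be its image under $\pi\colon x\mapsto[x,1]$.

For a totally real field $F$, the group $G^F=\mathrm{Res}_{F/\mathbb Q}G_F$ and the space $X^{[F:\mathbb Q]}$ form an adjoint Shimura datum containing $(G,X)$. For a suitable quadratic $F$, all $\mathbb Q$-simple factors of $G^F$ have real rank at least two. **Until Section 8.3 we assume that $G$ itself has this property.**

**Definition 2.1.** Two points $\pi(x)$ and $\pi(x')$ are *$B$-isogenous* if there are an isometry of $\mathbb Q$-Hodge structures $a\colon V_x\to V_{x'}$ and a positive integer $b\le B$ with $ba\Lambda\subset\Lambda$.

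**Theorem 2.2.** *Let $E\subset\mathbb C$ be a finitely generated field of definition of $S$. Every infinite subset of $S\cap\Sigma(H)$ contains a sequence $(s_i)$ with the following property. There are a constant $c$ and numbers $B_i\to\infty$ such that at least $B_i$ conjugates of $s_i$ over $E$ are $B_i^c$-isogenous to $s_i$.*

The Pila–Wilkie theorem is uniform in families, so it applies with the moving base point $s_i$. This gives Theorem 1.2.

To prove Theorem 2.2 we specialise to algebraic points. We then arrange that the groups $M_x$ are extensions of a fixed group $M$ by varying tori $T$. In Sections 4 and 5 we show that, in a fixed representation of $M$, the diameter of the Galois orbit of a lattice is polynomial in the cardinality of that orbit. In Section 6 we show that the degrees of the $s_i$ tend to infinity, and that they control the discriminants of the splitting fields of the tori. Section 7 constructs the isogenies.

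We write $\Gamma_E$ for the absolute Galois group of $E$, and $I_v$ for an inertia group at $v$. The letter $c$ denotes positive constants that may change from line to line, and $a\prec b$ means $a\le cb^c$. If $\omega(D)$ is the number of prime factors of $D$, then $c^{\omega(D)}=O_\epsilon(D^\epsilon)$ for every $\epsilon>0$.

## 3. Some preliminaries

### 3.1. Galois representations

We often use the following fact. If $C$ is a linear $\mathbb Q$-group with $C(\mathbb R)$ compact, then $C(\mathbb Q)$ meets each compact subgroup of $C(\mathbb A_f)$ in a finite group. This applies to the centraliser of $M_x$ in $G$, which fixes $x$.

Let $M$ be the quotient of $M_x$ by a central subgroup, and write $x$ also for the image of $x$. Let $X_M$ be its $M(\mathbb R)$-conjugacy class. At infinite level,
$$\mathrm{Sh}(M)(\mathbb C)=M(\mathbb Q)\backslash X_M\times M(\mathbb A_f).$$
Call $k\in M(\mathbb A_f)$ *neat* if it lies in a compact subgroup and the eigenvalues of $k_3$ are congruent to $1$ modulo $3$. If this holds in one faithful representation, it holds in all representations.

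Suppose that $[x,1]$ is algebraic and that $\sigma\in\Gamma_{\mathbb Q}$ fixes the reflex field of $M$. There is at most one neat $k$ with $\sigma[x,1]=[x,k]$. Indeed, two of them differ by a central rational element, which is neat and of finite order. We denote this $k$, when it exists, by $\rho_x(\sigma)$. By uniqueness, it is compatible with isomorphisms and central quotients.

**Lemma 3.1.1** (compare [UY]). *Let $s=\pi(x)$ be algebraic and let $\sigma$ fix the reflex field of $M_x$. Then $\sigma s=s$ if and only if $\rho_x(\sigma)\in M_x(\mathbb A_f)$ exists and lies in $K$.*

*Proof.* One direction is clear. Write $\sigma[x,1]=[x',m]$ in $\mathrm{Sh}(M_x)$. If $\sigma s=s$, then $x'=\gamma x$ and $m=\gamma k$ with $\gamma\in G(\mathbb Q)$ and $k\in K$. As $\gamma M_x\gamma^{-1}=M_{x'}\subset M_x$, the element $\gamma$ normalises $M_x$. The group $N_G(M_x)/M_x$ is compact over $\mathbb R$. The image of $\gamma$ in it equals that of $k^{-1}$, so it is neat and of finite order. Hence $\gamma\in M_x(\mathbb Q)$ and $[x',m]=[x,k]$. ∎

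### 3.2. Realisations

Let $\bar S$ be a smooth projective toroidal compactification with normal crossings boundary. Let $\mathcal V$ be the canonical extension of the filtered flat bundle attached to $V$, and put
$$\mathcal L=\bigotimes_i(\det\mathrm{gr}^i\mathcal V)^{\otimes i}.$$
This is the square of the log canonical bundle. Let $\mathbb V_p$ be the étale local system on $S$ with fibre $\Lambda_p=\Lambda\otimes\mathbb Z_p$. The Galois action on its fibres is given by the $p$-components of the $\rho_x$.

All these objects are defined over a number field $E$. A fixed projective model of $(\bar S,\mathcal L)$ over $O_E$ gives norms $\|\cdot\|_v$ on $\mathcal L$ at the finite places. At the infinite places we use the Hodge norm, for which $\alpha\otimes\bar\alpha^{-1}$ has length one for nonzero $\alpha\in\det V^{1,-1}$. Isomorphisms of Hodge structures preserve it.

Choose $N$, divisible by $6\,\mathrm{disc}(E)$, such that over $O_E[1/N]$ the model is smooth with relative normal crossings boundary. Let $\mathcal S$ be the complement of this boundary. For $E$ large and $N$ sufficiently divisible, the following facts are known.

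**(A)** The fibre of $\mathbb V_p$ at $s\in S(E)$ is de Rham at $v\mid p$, with $D_{\rm dR}=\mathcal V_s\otimes E_v$. An isomorphism between the $\mathbb Q$-Hodge structures at two algebraic points $s,s'$ induces an isomorphism $\mathcal V_s\to\mathcal V_{s'}$ over $\bar{\mathbb Q}$. The latter is compatible with these identifications, and its Galois conjugates again come from isomorphisms of Hodge structures. This is the functoriality of [Mi, Ch. II–III] and [DLLZ, Thm. 1.2 and §5], applied to the Mumford–Tate datum of $(s,s')$.

**(B)** Let $v\mid p$ be any finite place and $s\in S(E_v)$. The graded pieces of the Hodge–Tate filtration of $\Lambda\otimes\mathbb C_p$ are the $\mathrm{gr}^i\mathcal V_s\otimes\mathbb C_p(-i)$. The lattice $\Lambda_p$ gives them subquotient norms, whence a *Hodge–Tate norm* on $\mathcal L_s$. The logarithm of its ratio to $\|\cdot\|_v$ is bounded on $S(E_v)$. Indeed, the filtration and the description of its graded pieces extend to the pro-Kummer-étale site of the quasi-compact space $\bar S$ ([DLLZ], [RC, Thm. 4.2.1]); compare [PST].

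**(C)** For $v\mid p$ and $p\nmid N$, a Tate twist of $\mathbb V_p$ comes from a Fontaine–Laffaille module on the $v$-adic completion of $\mathcal S$. This is proved in [PST] and its appendix by Esnault and Groechenig. Up to the twist, the generic fibre of this module is $\mathcal V$, and its fibre at $s\in\mathcal S(O_v)$ is the Fontaine–Laffaille module of $\mathbb V_{p,s}$ [PST, §2].

We thus get a *Fontaine–Laffaille norm* on $\mathcal L_s$. Its ratio to $\|\cdot\|_v$ does not depend on $s$, because two line bundles on a connected smooth formal $O_v$-scheme with the same generic fibre differ by a power of $p$.

**(D)** The local system $\mathbb V_p$ extends to $\mathcal S[1/p]$. The characteristic polynomials of Frobenius at closed points are rational and independent of $p$ [KP]. Their roots have complex absolute value one by [La], since on each fibre of $\mathcal S$ the sheaf $\mathbb V_p\otimes\bar{\mathbb Q}_p$ is a sum of irreducible sheaves with trivial determinant. For $v\nmid N$, a point of $S(E_v)$ at which $\mathbb V_3$ is unramified lies in $\mathcal S(O_v)$ [BST, §§1–2].

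### 3.3. Mumford–Tate groups in a hybrid orbit

**Proposition 3.3.1.** *Every infinite subset of $S\cap\Sigma(H)$ contains a sequence of distinct points $s_i=\pi(x_i)$ for which there are a pair $(M,x_0)$ and exact sequences*
$$1\to T_i\to M_{x_i}\xrightarrow{\ \theta_i\ }M\to1,\qquad\theta_i\circ x_i=x_0,$$
*with $T_i$ a central torus, and with the following property. For each number field $E$, all but finitely many $T_i$ have no nontrivial character over $E$.*

*Proof.* The pair $(M_x^{\rm ad},x^{\rm ad})$ is determined by the polarisable Hodge structure $\mathfrak m_x$. There are finitely many possibilities for it, so we may assume it constant.

The groups $M_x$ lie in finitely many $G(\bar{\mathbb Q})$-conjugacy classes. Indeed, this holds for their derived groups. A maximal torus of $M_x$ can be conjugated into a fixed maximal torus of the normaliser of $M_x^{\rm der}$. It is generated by cocharacters with weights in $\{-1,0,1\}$ on $V$, and the fixed torus has finitely many of these.

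The Galois group acts on the based root datum of $M_x$ by permuting the weights of $V$. So there are finitely many possibilities for this root datum together with the image of Galois and the class of the Hodge cocharacter.

For a Galois number field $E$, let $T_x^E$ be the largest $E$-anisotropic subtorus of the centre of $M_x$. It is defined over $\mathbb Q$. The Galois action on the based root datum of $M_x/T_x^E$ factors through a fixed finite quotient. Hence, for fixed $E$, the pairs $(M_x/T_x^E,x)$ lie in finitely many isomorphism classes.

Choose $E$ and an infinite subset on which $\dim T_x^E$ is constant and as small as possible. Take in it a sequence on which the isomorphism class is constant. By minimality, enlarging $E$ changes $T_x^E$ for only finitely many terms. ∎

**3.3.2. Notation for Sections 5–7.** We fix such a sequence of *algebraic* points and drop the index $i$. Constants may depend on the sequence, but not on the term.

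Let $K_M\subset M(\mathbb A_f)$ be a compact open subgroup of neat elements. Take a Galois number field $E$ that splits $M$ and $M_{x_1}$, with $s_1\in S(E)$, and such that $\rho_0=\theta_1\rho_{x_1}$ maps $\Gamma_E$ into $K_M$. We are free to enlarge $E$ and to discard finitely many terms. So we always assume that $T$ has no nontrivial character over $E$.

Let $L$ be the splitting field of $T$ over $E$. It splits $M_x$, and is Galois of bounded degree over $\mathbb Q$. Put
$$D=|\mathrm{disc}\,L|,\qquad d=|\Gamma_L\cdot s|.$$
On the stabiliser of $s$ in $\Gamma_L$ we have $\theta\rho_x=\rho_0$.

The Galois and Weyl conjugates of the Hodge cocharacter of $x_0$ generate a maximal torus of $M$. Hence $M$ has only finitely many representations of bounded dimension with bounded Hodge weights.

## 4. Ramification at the bad places

For abelian varieties the following result is a consequence of semistable reduction. In general, the difficulty is the uniformity in $p$.

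**Theorem 4.1.** *Let $s\in S(E)$ and let $v$ be a place of $E$ above a prime $\ell$. There is an open subgroup of $I_v$ that acts on $\mathbb V_{p,s}$ through a pro-$p$ group for every $p\ne\ell$.*

*Proof.* Replacing $G$ by a suitable $G^F$, we may assume that $G_{\mathbb Q_\ell}$ has a Borel subgroup. We may also assume that $E$ is Galois and splits $G$. We first find a polydisc on which all the sheaves $\mathbb V_p/p$ are geometrically constant.

By weak approximation in $\mathrm{Lie}\,G$ there is a maximal $\mathbb Q$-torus $R\subset G$ such that:

- $R(\mathbb R)$ is compact;
- $R_{\mathbb Q_\ell}$ lies in a Borel subgroup defined over $\mathbb Q_\ell$;
- $\Gamma_E$ acts on $X^*(R)$ through the whole Weyl group.

For the last condition one prescribes, at auxiliary primes split in $E$, unramified tori belonging to all conjugacy classes of the Weyl group.

The torus $R$ fixes a special point $y\in X^+$. The roots occurring in the tangent space at $y$ lie in some positive system. By the third condition we can choose an $E$-embedding $\bar{\mathbb Q}\to\bar E_v$ that makes them positive for the Borel subgroup. Let $\lambda$ be the sum of the positive coroots; it is defined over $\mathbb Q_\ell$. As $R$ has finite class number, a power of $\lambda(\ell)$ lies in $R(\mathbb Q)(K\cap R(\mathbb A_f))$. We obtain $\gamma\in R(\mathbb Q)$ that lies in $K_p$ for all $p\neq\ell$, and whose eigenvalues on the tangent space at $y$ have $v$-adic absolute value less than one.

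The Hecke correspondence of $\gamma$ has a branch fixing $\pi(y)$. Over a finite extension $k$ of $E_v$, this branch is an analytic germ $g$ with contracting derivative. So $g$ maps a small closed polydisc $U$ around $\pi(y)$ to itself, and the $g^j(U)$ shrink to $\pi(y)$.

For all $p\neq\ell$ we have $g^*\mathbb V_p\cong\mathbb V_p$ on $U$. In some neighbourhood of $\pi(y)$, the sheaf $\mathbb V_p/p$ is the pullback from $\mathrm{Spec}\,k$ of its fibre at $\pi(y)$. Pulling back by $g^j$ shows that this holds on all of $U$. By the reciprocity law at $y$, an open subgroup of inertia acts trivially on all these fibres. We enlarge $k$ so that they are unramified.

Choose a smooth geometrically connected curve in $S_k$ through $s$ and $\pi(y)$. Apply Lemma 4.2 below to the covers parametrising bases of $\mathbb V_p/p$. It shows that the extensions of $k$ cut out by the $\mathbb V_{p,s}/p$ have differents of bounded valuation.

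Their Galois groups are solvable. By Mal'cev's theorem each has a subgroup of bounded index that is triangularisable over $\bar{\mathbb F}_p$. Since $k$ has finitely many extensions of bounded degree, we may enlarge $k$ so that all these representations are triangularisable.

The different of a Galois extension with group $\Gamma$ has valuation $\int_{-1}^\infty(1-|\Gamma^u|^{-1})\,du$. So the diagonal characters have bounded conductor. By local class field theory they are all trivial on one open subgroup of inertia. This subgroup acts unipotently on every $\mathbb V_{p,s}/p$. ∎

**Lemma 4.2.** *Let $C$ be a smooth geometrically connected curve over a finite extension $k$ of $\mathbb Q_\ell$. Let $s\in C(k)$ and let $U\subset C^{\rm an}$ be a closed disc. Consider finite étale covers $C'\to C$ whose restriction to $U$ is the pullback of an unramified $k$-algebra. For such a cover, of degree $r$, the discriminant of $C'_s$ has valuation at most $cr$, with $c$ independent of the cover.*

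*Proof.* Take a regular projective model of the compactification of $C$. We arrange that the components $F_0,\dots,F_m$ of its special fibre are smooth, and that $F_0$ corresponds to the Gauss point of $U$. Let $\mathcal B$ be the integral closure of the structure sheaf in $C'$. It is locally free of rank $r$.

The discriminant of $\mathcal B$ is an effective divisor $\mathfrak D=\mathfrak H+\sum d_iF_i$ in the class of $(\det\mathcal B)^{-2}$. Here $d_0=0$, and the horizontal part $\mathfrak H$ is at most $r$ times the closure of the boundary of $C$.

We claim that $\deg\mathcal B|_F\le cr$ for each $F=F_i$. For $t\geq0$, let $\mathcal B_t$ be the sheaf of sections on which all valuations extending $\mathrm{ord}_F$ are at least $t$. Put $\mathrm{gr}_t=\mathcal B_t/\mathcal B_{>t}$. These sheaves are torsion free on $F$ and vanish for irrational $t$. Moreover,
$$\mathrm{gr}_{t+1}=\mathrm{gr}_t(-F),\qquad \deg\mathcal B|_F=\sum_{0\le t<1}\deg\mathrm{gr}_t.$$
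Let $\mathcal N\subset\mathrm{gr}_t$ be invertible, with $t<1$. Raising to the $j$-th power embeds $\mathcal N^j$ in $\mathrm{gr}_0(-jtF)$ whenever $jt$ is an integer. Letting $j$ grow gives $\deg\mathcal N\le-tF^2\le-F^2$. Hence $\mathrm{gr}_t$ has no global sections after twisting by a fixed line bundle on $F$. Riemann–Roch gives $\deg\mathrm{gr}_t\le c\,\mathrm{rank}\,\mathrm{gr}_t$, and the claim follows.

Thus $\mathfrak D\cdot F_i\ge-cr$, and so $-\sum_{j\ne0}(F_i\cdot F_j)d_j\le cr$. The matrix $(-F_i\cdot F_j)_{i,j\ne0}$ is positive definite with nonpositive off-diagonal entries. Its inverse therefore has nonnegative entries, and $d_j\le cr$ for all $j$. The restriction of $\mathcal B$ to the section through $s$ is then an order in $C'_s$ whose discriminant has valuation at most $cr$. ∎

## 5. Galois orbits of lattices

Let $W$ be a rational representation of $M$, of dimension $n$. It is a summand of a tensor construction on $V_{x_1}$. By Theorem 4.1, (C) and (D), after enlarging $E$ and $N$ the action $\rho_0$ on $W_p=W\otimes\mathbb Q_p$ satisfies:

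**(a)** for $v\nmid p$, the image of $I_v$ is a pro-$p$ group, and it is trivial if also $v\nmid N$;

**(b)** for $v\mid p$ and $p\nmid N$, it is crystalline with bounded Hodge–Tate weights.

The group $\Gamma_E$ acts on the lattices of $W$ through $\mathrm{GL}(W\otimes\mathbb A_f)$.

**Theorem 5.1.** *After a finite extension of $E$ the following holds. If a lattice $\Lambda'\subset W$ has a $\Gamma_E$-orbit of cardinality $e$, then there is a positive integer $\delta\prec e$ such that $\delta\rho_0(\sigma)\Lambda'\subset\Lambda'$ for all $\sigma\in\Gamma_E$.*

We begin with an elementary remark. Let $u\in\mathrm{GL}_n(\mathbb Z_p)$ have eigenvalues $\lambda_i$, and let $m\geq1$. Then
$$\Delta_m(u)\,u\in\mathbb Z_p[u^m],\qquad\text{where }\ \Delta_m(u)=\prod_{i<j}(\lambda_i^{m-1}+\lambda_i^{m-2}\lambda_j+\dots+\lambda_j^{m-1}).\tag{5.1.1}$$
Indeed, $\Delta_m(u)$ is the determinant of $1,X^m,\dots,X^{m(n-1)}$ with respect to $1,X,\dots,X^{n-1}$, modulo the characteristic polynomial of $u$.

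Suppose that $u\equiv1\bmod p^2$, or that $u$ generates a pro-$p$ group and $p>n+1$. Then each $\lambda_i-1$ has valuation greater than $1/(p-1)$. So each factor of $\Delta_{p^a}(u)$ has valuation $a$, and
$$p^{an^2}u\in\mathbb Z_p[u^{p^a}].\tag{5.1.2}$$

**Lemma 5.2.** *Let $p$ be large in terms of $r$ and $b$. Let $I$ be the inertia group of $\mathbb Q_p$ and $P$ its wild subgroup. Let $Q$ be an $I$-stable lattice in an $r$-dimensional crystalline representation with weights in $[-b,b]$.*

1. *A lattice in $Q[1/p]$ whose $I$-orbit has fewer than $\sqrt p$ elements is $I$-stable.*
2. *If $w\in Q\smallsetminus pQ$ spans a $P$-stable submodule of $Q/p^{2r}Q$, then it spans an $I$-stable line in $Q/pQ$.*

*Proof.* Let $t$ be a topological generator of a complement of $P$ in $I$. By [FL], the ratios of its eigenvalues modulo $p$ have the form $\zeta^{\sum_{i<h}a_ip^i}$, with $\zeta$ a generator of $\mathbb F_{p^h}^*$ and $|a_i|\le2b$. For $m<\sqrt p$ we have $|m\sum a_ip^i|<p^h-1$. So such a ratio has trivial $m$-th power only if it is trivial. Thus $\Delta_m(t)$ is a unit, and
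$$t\in\mathbb Z_p[t^m]\subset\mathrm{End}(Q)\qquad\text{for }1\le m<\sqrt p.\tag{5.2.1}$$
This proves (1), since $P$ acts trivially on a set with fewer than $p$ elements.

For (2), let $\kappa_i\colon P\to(\mathbb Z/p^{2r})^*$ be the character of the eigenvector $t^iw$. For $g\in P$, each $\kappa_i(g)$ is a root modulo $p^{2r}$ of the characteristic polynomial of $g$. It is therefore congruent modulo $p^2$ to one of the $r$ eigenvalues of $g$. So, for each $g$, two of $\kappa_0(g),\dots,\kappa_r(g)$ agree modulo $p^2$.

A pro-$p$ group is not the union of fewer than $p$ proper open subgroups. Hence two of the characters $\kappa_0,\dots,\kappa_r$ agree modulo $p^2$. The $\kappa_0$-eigenspace $Q'\subset Q/p^2Q$ is thus stable under $t^m$ for some $1\le m\le r$. By (5.2.1) it is stable under $t$.

Extend scalars to a ring $O=W(\mathbb F_{p^h})$ containing the eigenvalues of $t$, and write $w$ as a sum of eigenvectors $w_\psi$ of $t$. Modulo $p^2$ they lie in $Q'\otimes O$. If $w_\psi\not\equiv0\bmod p$, it spans an $I$-stable free $O/p^2$-module of rank one.

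The Fontaine–Laffaille functor is exact and fully faithful, and its image is stable under subobjects [FL]. So this submodule comes from a Fontaine–Laffaille module of rank one over $W(\bar{\mathbb F}_p)\otimes O/p^2$. Such a module is determined by its $h$ filtration jumps. The character of $I$ on the submodule is therefore $\prod_{i<h}\vartheta_i^{a_i}$, with $|a_i|\le b$, where the $\vartheta_i\colon I\to O^*$ are the Frobenius conjugates of a Lubin–Tate character.

On $P$, which $\vartheta_0$ maps onto $1+pO$, this character is $1+pz\mapsto1+p\sum a_iz^{p^i}$. So $\kappa_0$ determines the $a_i$, and hence determines $\psi$. Therefore only one $w_\psi$ is nonzero modulo $p$. ∎

*Proof of Theorem 5.1.* Serre's criterion [Se1, Thm. 1] says that a family of $p$-adic representations of bounded dimension satisfying (a) becomes independent over a finite extension. So we may assume that the image of $\Gamma_E$ is the product of its projections $U_p\subset\mathrm{GL}(W_p)$. Then $e=\prod e_p$, with $e_p=|U_p\cdot\Lambda'_p|$.

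For large $p$, let $U_p^\circ$ be the closed subgroup generated by all pro-$p$ subgroups and all inertia groups above $p$. The quotient $U_p/U_p^\circ$ is a subquotient of $\mathrm{GL}_n(\mathbb F_p)$ of order prime to $p$. By Jordan's theorem, in the form given in [Se1], it has an abelian normal subgroup of bounded index. By (a) it is unramified at all finite places. Hermite's theorem and the finiteness of class groups then give a finite extension $E'$ such that $\Gamma_{E'}$ maps into all these $U_p^\circ$.

For the finitely many other $p$, let $U_p^\circ$ be the subgroup acting trivially modulo $p^2$ on a fixed stable lattice, and enlarge $E'$ accordingly. It suffices to find powers $\delta_p\le e_p^c$ of $p$ with $\delta_pU_p^\circ\Lambda_p'\subset\Lambda'_p$. For the small $p$ this follows from (5.1.2). For large $p$ with $e_p<\sqrt p$ we can take $\delta_p=1$: pro-$p$ subgroups fix $\Lambda'_p$, and so do the inertia groups, by Lemma 5.2(1).

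Let $p$ be large and $e_p\ge\sqrt p$. Let $\Lambda^+$ be the smallest $U_p^\circ$-stable lattice containing $\Lambda'_p$. Choose a basis $(w_i)$ of $\Lambda^+$ such that $(p^{a_i}w_i)$ is a basis of $\Lambda'_p$, with $0=a_1\le\dots\le a_n$. Fix $j<n$, and put $k=a_{j+1}-a_j$ and $r=\binom nj$.

An endomorphism preserving both lattices preserves $\langle w_1,\dots,w_j\rangle$ modulo $p^k$. Suppose that $p^k\ge p^{2r}e_p^{n^2}$. By (5.1.2), every pro-$p$ subgroup of $U_p^\circ$ then preserves this submodule modulo $p^{2r}$. Apply Lemma 5.2(2) to $w_1\wedge\dots\wedge w_j$. It shows that $\langle w_1,\dots,w_j\rangle+p\Lambda^+$ is $U_p^\circ$-stable. This lattice contains $\Lambda'_p$, which contradicts the minimality of $\Lambda^+$.

So all the gaps satisfy $p^k<p^{2r}e_p^{n^2}\le e_p^c$, and $\delta_p=p^{a_n}$ will do. ∎

## 6. Lower bounds for Galois orbits

**Theorem 6.1.** *In the notation of 3.3.2, we have $D\prec d$, and $d$ tends to infinity along the sequence.*

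### 6.2. The case where $T$ is trivial

Here $L=E$ and $D$ is constant. Suppose that $d$ is bounded on a subsequence. Passing to a further subsequence and renumbering, we have isomorphisms $f\colon V_{x_1}\to V_x$ of representations of $M$. Put $W=V_{x_1}$ and $\Lambda'=f^{-1}\Lambda$. Then $\rho_x=f\rho_0f^{-1}$ on all of $\Gamma_E$.

By Lemma 3.1.1 the orbit of $\Lambda'$ has bounded size. For large $p$, an inertia group above $p$ fixes $\Lambda'_p$ by Lemma 5.2(1). It acts trivially at the other primes, so it fixes $s$. By Hermite's theorem we may therefore assume that all the $s$ lie in $S(E)$.

The lattices $\Lambda'$ are now $\Gamma_E$-stable. We take $N$ so divisible that $s_1\in\mathcal S(O_E[1/N])$. By (D), all the $s$ then lie in $\mathcal S(O_E[1/N])$.

Let $h(s)$ be the arithmetic degree of $\mathcal L_s$ for the norms $\|\cdot\|_v$. For large $k$, sections $\varphi_0,\dots,\varphi_r$ of $\mathcal L^k$ vanishing on the boundary embed $S$ in $\mathbb P^r$. These cusp forms have bounded norm at every place, and norm at most one at almost all places. So the Weil height of $(\varphi_0(s):\dots:\varphi_r(s))$ relative to $E$ is at most $kh(s)+c$. We will contradict Northcott's theorem by showing that $h(s)$ is bounded.

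By (A), $f$ induces an isomorphism $\mathcal L_{s_1}\to\mathcal L_s$. It is defined over every $E_v$, hence over $E$, and it is isometric at the infinite places. For a generator $\alpha$ of $\mathcal L_{s_1}$ we get
$$h(s)-h(s_1)=\sum_p\epsilon_p,\qquad\epsilon_p=\sum_{v\mid p}[E_v:\mathbb Q_p]\log\frac{\|\alpha\|_v}{\|f\alpha\|_v}.$$
We show that $\epsilon_p=0$ for $p>c$, and that each $\epsilon_p$ is bounded.

For a $\Gamma_E$-subquotient $Q$ of $W_p$, let $t_v(Q)=\sum_i i\dim\mathrm{gr}^iD_{\rm dR}(Q)$. For $p\nmid N$ and a subquotient $Q$ of $\Lambda/p\Lambda$, define $t_v(Q)$ in the same way from its Fontaine–Laffaille module.

**Lemma 6.2.1.** *The integer $m=\sum_{v\mid p}[E_v:\mathbb Q_p]t_v(Q)$ vanishes for all subquotients $Q$ of $W_p$. For $p>c$ it also vanishes for all subquotients $Q$ of $\Lambda/p\Lambda$.*

*Proof.* View $\det Q$ as a character of the idèle classes of $E$, and restrict it to those of $\mathbb Q$. Let $\chi_p$ be the cyclotomic character.

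In the first case the restriction is $\chi_p^{-m}$ times a character of finite order, because $\chi_p^{t_v(Q)}\det Q$ has finite order on $I_v$. In the second case it is exactly $\chi_p^{-m}\bmod p$. Indeed, $\det Q=\chi_p^{-t_v(Q)}$ on $I_v$ by [FL], and $\det Q$ is unramified away from $p$ by (a).

Evaluate at a prime $\ell\nmid Np$. The value is a product of eigenvalues of Frobenius at the places above $\ell$, or the reduction of such a product. By (D) these products lie in a finite set of algebraic numbers of absolute value one, which depends only on $\ell$.

In the first case we get $|\ell^m|=1$. In the second case $m$ is bounded and we keep $\ell$ fixed. If $m\neq0$, then $p$ divides the norm of one of finitely many nonzero algebraic numbers. ∎

*Large $p$.* By (C) we may compute $\epsilon_p$ with the Fontaine–Laffaille norms of $\Lambda_p$ and $\Lambda'_p$. These lattices are joined by a chain of inclusions of stable lattices with simple quotients $Q$. By the Brauer–Nesbitt theorem, each $Q$ is a subquotient of $\Lambda/p\Lambda$. The Fontaine–Laffaille functor is exact, also on graded pieces. So each step changes the norm at $v$ by the factor $p^{\pm t_v(Q)}$, with a sign independent of $v$. Lemma 6.2.1 gives $\epsilon_p=0$.

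*Fixed $p$.* By (B) we may use the Hodge–Tate norms, up to a bounded error. The Hodge–Tate grading of $W\otimes\mathbb C_p$ at $v$ is given by a cocharacter of the Zariski closure of the Galois image. So its projectors, multiplied by a fixed power of $p$, lie in the $O_{\mathbb C_p}$-span of that image. Hence every stable lattice, tensored with $O_{\mathbb C_p}$, is at bounded distance from a graded lattice.

For graded lattices, the norm on $\bigotimes_i(\det\mathrm{gr}^i)^{\otimes i}$ is multiplicative in exact sequences. Fix a Jordan–Hölder filtration of $W_p$. Up to a bounded error, $\epsilon_p$ is then the sum of the analogous quantities for the lattices induced on the simple subquotients $Q$.

In each such $Q$ the stable lattices form finitely many homothety classes. Multiplying a lattice by $p$ changes its contribution by $\pm\sum_v[E_v:\mathbb Q_p]t_v(Q)\log p$, which is zero by Lemma 6.2.1. So $\epsilon_p$ is bounded. This proves Theorem 6.1 when $T$ is trivial.

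### 6.3. The case where $T$ is not trivial

By Hermite's theorem and Proposition 3.3.1, $D$ tends to infinity. It remains to show that $D\prec d$.

For a special point $y$, let $L_y$ be the splitting field of the torus $M_y$, and put $D_y=|\mathrm{disc}\,L_y|$. We use the following result.

**Theorem 6.3.1** ([BSY], [PST]). *In a fixed Shimura variety of adjoint type, all special points $[y,g]$ satisfy $D_y\prec[\mathbb Q([y,g]):\mathbb Q]$.*

We need a version that does not involve the level induced on $M_y$. Let $K_y$ be the maximal compact subgroup of $M_y(\mathbb A_f)$. Let $h_y$ be the size of a $\Gamma_{L_y}$-orbit in $\mathrm{Sh}_{K_y}(M_y)$.

**Proposition 6.3.2.** *For special $y\in X$ we have $D_y\prec h_y$.*

*Proof.* Choose a maximal $\mathbb Q$-torus $R\supset M_y$ of $G$, and let $\tilde R$ be its preimage in $G^{\rm sc}$. We first construct embeddings $j_p\colon R_{\mathbb Q_p}\to G_{\mathbb Q_p}$, conjugate to the inclusion over $\bar{\mathbb Q}_p$, such that
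$$[K_y:K']\le c^{1+\omega(D_y)},\qquad\text{where } K'=K_y\cap\prod_pj_p^{-1}(K_p).\tag{6.3.3}$$

For a fixed small $p$ there are finitely many $G(\mathbb Q_p)$-conjugacy classes of maximal tori. So a conjugate of the inclusion gives a bounded local index.

For $p>c$ we have $K_p=\mathcal G(\mathbb Z_p)$ with $\mathcal G$ reductive. Let $A$ be the largest unramified subtorus of $R_{\mathbb Q_p}$, viewed as a torus over $\mathbb Z_p$. Conjugate it, over $\bar{\mathbb Q}_p$, into a maximal torus of $\mathcal G$. The resulting map commutes with Frobenius up to an element of the Weyl group. By Lang's theorem, the twist of the torus by that element is again a maximal torus of $\mathcal G$. So a conjugate $j\colon A\to\mathcal G$ of the inclusion is defined over $\mathbb Z_p$.

The centraliser $\mathcal C$ of $j(A)$ is reductive over $\mathbb Z_p$, hence quasi-split over $\mathbb Q_p$. The conjugates of the inclusion of $R$ that extend $j$ form a Galois-stable $\mathcal C(\bar{\mathbb Q}_p)$-conjugacy class of embeddings as a maximal torus. In a quasi-split group such a class has a rational member $j_p$ [Kot, §2].

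For large $p$, a compact pro-$p$ subgroup of $\mathcal C(\mathbb Q_p)$ lies in a parahoric subgroup, and hence in an Iwahori subgroup. After conjugating in $\mathcal C(\mathbb Q_p)$, we may thus assume that $j_p$ maps both $A(\mathbb Z_p)$ and the pro-$p$ part of $K_{y,p}$ into $K_p$. The local index is then at most $|H^1(I,X_*(M_y))|$, where $I$ is the inertia group in $\mathrm{Gal}(L_y/\mathbb Q)$. This is bounded, and equals one if $p\nmid D_y$. So (6.3.3) holds. For almost all $p$ we can take $j_p$ to be the inclusion, and we do so.

The $j_p$ define classes $\xi_p\in H^1(\mathbb Q_p,\tilde R)$, almost all zero. Put $\xi_\infty=0$. These classes need not come from a global one, and we remove the obstruction by a base change.

The degree of the splitting field of $R$ divides an integer $n_0$ that depends only on $G$. Fix a totally real field $F$ of degree $2n_0$ with no proper subfield other than $\mathbb Q$. It is linearly disjoint from the splitting field of $R$. Hence $H^1(F,X^*(\tilde R))=H^1(\mathbb Q,X^*(\tilde R))$, and this group is killed by $n_0$. Consider the Tate–Nakayama exact sequence
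$$H^1(F,\tilde R)\to\bigoplus_wH^1(F_w,\tilde R)\to H^1(F,X^*(\tilde R))^\vee.$$
Restriction from $\mathbb Q$ to $F$ multiplies the image of $(\xi_p)$ in the last group by $[F:\mathbb Q]$. So the restriction of $(\xi_p)$ comes from a class $\xi\in H^1(F,\tilde R)$.

By the Hasse principle, $\xi$ dies in $H^1(F,G^{\rm sc})$. It therefore gives an embedding $j'\colon R_F\to G_F$. This embedding is $G(F_w)$-conjugate to $j_p$ for $w\mid p$, and to the inclusion for real $w$.

Choose $g\in G^F(\mathbb A_f)$ with $g^{-1}j'g=(j_p)_p$. The point $[j'y,g]$ is special in the fixed Shimura variety of $G^F$, at a fixed level containing $K$. Its Mumford–Tate group is isomorphic to $M_y$. It lies in the image of $\mathrm{Sh}_{K'}(M_y)$, so its degree is at most $c^{1+\omega(D_y)}h_y$. Theorem 6.3.1 concludes the proof. ∎

We return to the point $s=\pi(x)$. Fix a special point $y_0$ in the component of $X_M$ that contains $x_0$. Enlarge $E$ so that it splits $M_{y_0}$ and so that $[y_0,1]\in\mathrm{Sh}_{K_M}(M)(E)$. Let $y\in M_x(\mathbb R)^+x$ be the lift of $y_0$.

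The point $y$ is special, and $M_y$ maps onto $M_x^{\rm ab}$. So $L=EL_y$ and $D\prec D_y$. By Proposition 6.3.2 it suffices to show that $h_y\le cd$.

Let $\mathcal K$ be the group of $m\in\theta^{-1}(K_M)$ whose image in $M_x^{\rm ab}(\mathbb A_f)$ lies in the maximal compact subgroup. It is compact and open. Let $Y$ be the component of $\mathrm{Sh}_{\mathcal K}(M_x)$ through $[x,1]$ and $[y,1]$. The group $\mathcal K$ contains the image of a fixed compact open subgroup of $M^{\rm sc}(\mathbb A_f)$. So $Y$ has bounded degree over its image in $\mathrm{Sh}_{K_M}(M)$.

By Lemma 3.1.1, the stabiliser of $s$ in $\Gamma_L$ fixes $[x,1]\in Y$. It therefore preserves the fibre of $Y$ over $[y_0,1]$. Hence the $\Gamma_L$-orbit of $[y,1]$ in $\mathrm{Sh}_{\mathcal K}(M_x)$ has at most $cd$ elements.

Finally, the fibre of $\mathrm{Sh}_{\mathcal K\cap M_y(\mathbb A_f)}(M_y)\to\mathrm{Sh}_{\mathcal K}(M_x)$ over $[y,1]$ has bounded size. To see this, let $C$ be the centraliser of $M_y$ in $M_x$. A point of the fibre is $[y,\gamma k]$ with $\gamma\in C(\mathbb Q)$ and $k\in\mathcal K\cap C(\mathbb A_f)$. It is determined by the image of $\gamma$ in $(C/M_y)(\mathbb Q)$. These images lie in a finite subgroup, and by Minkowski's theorem its order is bounded in terms of $\dim G$.

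So $h_y\le cd$, and Theorem 6.1 is proved. ∎

## 7. Isogenies between Galois conjugates

**Theorem 7.1.** *In the notation of 3.3.2, with $E$ large enough, there is a subgroup $\Gamma'\subset\Gamma_L$ of index at most $c^{1+\omega(D)}$ such that $s$ and $\sigma s$ are $cd^c$-isogenous for all $\sigma\in\Gamma'$.*

Let $\mathcal E=\mathrm{End}_T(V)$ and $\mathcal A=\mathcal E\cap\mathrm{End}(\Lambda)$. Let $\mathcal Z$ be the centre of $\mathcal E$. It is the span of $T(\mathbb Q)$, and is a product of subfields of $L$.

The group $M=M_x/T$ acts on $\mathcal E$ by conjugation. By 3.3.2, only finitely many representations of $M$ arise in this way. The stabiliser of $s$ in $\Gamma_L$ fixes the lattice $\mathcal A$. So, after enlarging $E$, Theorem 5.1 gives an integer $\delta\prec d$ with
$$\delta\,\rho_0(\tau)\mathcal A\subset\mathcal A\qquad\text{for all }\tau\in\Gamma_E.\tag{7.1.1}$$

**Proposition 7.2.** *There is a positive integer $b\prec d$ with $bO_{\mathcal Z}\subset\mathcal A$.*

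*Proof.* Write $V_L=\bigoplus V_\chi$ according to the characters of $T$. It suffices to show that the projectors onto the $V_\chi$ lie in $b^{-1}\mathcal A\otimes O_L$. Fix two weights $\chi\ne\chi'$. The character
$$\eta=(\det V_\chi)^{\dim V_{\chi'}}(\det V_{\chi'})^{-\dim V_\chi}$$
of $M_x$ restricts to a positive power of $\chi/\chi'$ on $T$. Hence it is not fixed by $\Gamma_E$.

Let $\mu$ be the Hodge cocharacter of $M_x^{\rm ab}$, and $r$ the reciprocity morphism over $L$. Then
$$\eta(r(a))=\prod_{g\in\mathrm{Gal}(L/\mathbb Q)}g(a)^{\langle\eta,g\mu\rangle}.$$
The $g\mu$ generate $M_x^{\rm ab}$. So the exponent is not constant on the cosets of the normal subgroup $\mathrm{Gal}(L/E)$. Let $w$ be the number of roots of unity in $L$. We can choose $\tau\in\Gamma_E$ such that
$$\nu(a):=\eta(r(\tau a/a))^w=\prod_gg(a)^{n_g}$$
has exponents $n_g$ that are bounded and not all zero.

Let $A\subset\hat O_L^*$ be the group of unit idèles whose Artin symbol is the image of some $\sigma\in\Gamma_L$ fixing both $s$ and $\tau^{-1}s$. Its index is at most $d^2$. For such $a$ and $\sigma$ put
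$$t_a=\rho_x(\tau\sigma\tau^{-1})\cdot{}^{\rho_0(\tau)}\rho_x(\sigma^{-1}),$$
where the superscript denotes the conjugation action of $M$ on $M_x$.

Then $\theta(t_a)=1$, so $t_a\in T(\mathbb A_f)$. Both values of $\rho_x$ lie in $\mathcal A\otimes\hat{\mathbb Z}$. By (7.1.1), so does $\delta t_a$. The determinants of $t_a$ on the weight spaces are units, so $\chi(t_a)$ and $\chi'(t_a)$ are units. By the reciprocity law, $\eta(\rho_x(\sigma))/\eta(r(a))$ is a root of unity in $L$. Hence $\eta(t_a)^w=\nu(a)$, and
$$\chi(t_a)-\chi'(t_a)\ \text{ divides }\ \nu(a)-1\ \text{ in }\hat O_L.\tag{7.2.1}$$

For each $p$, let $k_p\geq0$ be least such that, at every $\mathfrak p\mid p$, some $\nu(a)-1$ with $a\in A$ divides $p^{k_p}$. We bound $f=\prod p^{k_p}$; the argument also shows that it is finite.

If $k_p\ge1$, there is a prime $\mathfrak p\mid p$ with $\nu(A)\equiv1\bmod p^{k_p-1}\mathfrak p$. Let $b_p$ be the order of $\nu((O_L\otimes\mathbb Z_p)^*)$ modulo $p^{k_p-1}\mathfrak p$. Then $\prod b_p\le d^2$.

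Fix $g_0$ with $n_{g_0}\ne0$. By Cramer's rule there is $\xi$ in a basis of $O_L$ such that $\sum n_gg(\xi)$ divides $n_{g_0}D$ at $\mathfrak p$. The unit $\exp(p^2\xi)$ then shows that
$$b_p\ge p^{k_p-3}|n_{g_0}D|_p.$$
If $p$ is large and $p\nmid D$, we also have $b_p\ge\sqrt p$. Indeed, on one of the residue fields above $p$, the map $\nu\bmod\mathfrak p$ has the form $z\mapsto z^{\sum a_ip^i}$, with the $a_i$ bounded and not all zero. For such $p$ we get $p^{k_p}\le b_p^7$. Altogether $f\le cD^4d^{14}$, and $f\prec d$ by Theorem 6.1.

By (7.2.1), at each prime $\mathfrak p$ there is $a\in A$ such that
$$\delta f\,\frac{t_a-\chi'(t_a)}{\chi(t_a)-\chi'(t_a)}\in\mathcal A\otimes O_{L,\mathfrak p}.$$
The fraction acts as $1$ on $V_\chi$ and as $0$ on $V_{\chi'}$. The product of these fractions over all $\chi'\ne\chi$ is the projector onto $V_\chi$. ∎

*Proof of Theorem 7.1.* Let $\Gamma'$ be the group of $\sigma\in\Gamma_L$ such that $\sigma[x,1]=[x,m]$ in $\mathrm{Sh}(M_x)$ for some $m$ with $\theta(m)=\rho_0(\sigma)$. We first bound its index.

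For any $\sigma\in\Gamma_L$, write $\sigma[x,1]=[x',m]$. There is $\gamma\in M(\mathbb Q)$ with $\theta x'=\gamma x_0$ and $\theta(m)=\gamma\rho_0(\sigma)$. The class of $\gamma$ in $M(\mathbb Q)/\theta M_x(\mathbb Q)\subset H^1(\mathbb Q,T)$ depends only on $\sigma$. Since $\theta x'$ determines $x'$, two elements with the same class lie in the same coset of $\Gamma'$.

For large $p\nmid D$, the hyperspecial group $K_{M,p}$ lifts to $M_x(\mathbb Q_p)$ by Lang's theorem. So the class is trivial at these $p$. The groups $H^1(\mathbb Q_v,T)$ and the Tate–Shafarevich group of $T$ have orders bounded in terms of $\dim T$. Hence there are at most $c^{1+\omega(D)}$ classes.

Now let $\sigma\in\Gamma'$, with $m$ as in the definition. For two lattices or fractional ideals, write $\Lambda_1\approx\Lambda_2$ if there is a positive integer $b'\prec d$ with $b'\Lambda_1\subset\Lambda_2$ and $b'\Lambda_2\subset\Lambda_1$.

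Put $\Lambda^*=O_{\mathcal Z}\Lambda$ and $\mathcal A^*=\mathrm{End}_{O_{\mathcal Z}}(\Lambda^*)$. By Proposition 7.2 we have $\Lambda^*\approx\Lambda$ and $b\mathcal A^*\subset\mathcal A$. By (7.1.1), applied to $\sigma^{-1}$, the lattice $m\Lambda$ is stable under $\delta\mathcal A$. So $m\Lambda\approx\mathcal A^*m\Lambda$. The latter lattice is stable under $\mathcal A^*$, so it equals $\mathfrak a\Lambda^*$ for a fractional ideal $\mathfrak a$ of $\mathcal Z$.

Adjunction for the Killing form sends $t\in T(\mathbb Q)$ to $t^{-1}$. It thus induces an involution $z\mapsto\bar z$ of $\mathcal Z$. Since $m$ is an isometry, taking dual lattices gives
$$\mathfrak a\Lambda^*\approx m\Lambda\approx(m\Lambda)^\vee\approx\bar{\mathfrak a}^{-1}\Lambda^*.$$
So $\mathfrak a\bar{\mathfrak a}\approx O_{\mathcal Z}$. Choose one prime from each pair $\mathfrak p\ne\bar{\mathfrak p}$, and let $\mathfrak b$ be the part of $\mathfrak a$ supported at the chosen primes. Then $\mathfrak a\approx\mathfrak b\bar{\mathfrak b}^{-1}$.

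By Minkowski's bound and $D\prec d$, there is $\beta\in\mathcal Z^*$ with $\mathfrak b\approx\beta O_{\mathcal Z}$. The element $q=\beta/\bar\beta$ is an isometry of the Hodge structure $V_x$, and $q\Lambda\approx m\Lambda$.

As $\sigma s=[x,m]$ lies in $S$, there is $\gamma\in G(\mathbb Q)$ with $\gamma x\in X^+$ and $\gamma m\in K$. Then $\sigma s=\pi(\gamma x)$, and $\gamma q\colon V_x\to V_{\gamma x}$ is an isometry with $\gamma q\Lambda\approx\Lambda$. ∎

## 8. Proof of the main result

### 8.1. Proof of Theorem 2.2 for algebraic points

Suppose that the points are algebraic and that $E$ is a number field. Take a sequence as in 3.3.2. By Theorems 6.1 and 7.1, $d$ tends to infinity, and $|\Gamma'\cdot s|\ge d/c^{1+\omega(D)}\ge\sqrt d$ for large $d$. All points of $\Gamma'\cdot s$ are $cd^c$-isogenous to $s$. So $B=\sqrt d$ has the required property.

### 8.2. Proof of Theorem 2.2 in general

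We may assume that $(M_x^{\rm ad},x^{\rm ad})$ is a fixed pair $(M,x_0)$ on the given infinite set. Let $S_M$ be the connected Shimura variety attached to $M$ as in Section 2, and let $s_0$ be the image of $x_0$. Enlarge $E$ so that $s_0\in S_M(E)$.

Let $\Sigma'$ be the set of $s\in S(\mathbb C)$ such that the smallest special subvariety through $(s_0,s)$ is finite over $S_M$. It contains the given set and lies in $S(\bar E)$. It is $\Gamma_E$-stable, since conjugates of special subvarieties are special [Mi].

Write $E$ as the function field of a smooth geometrically connected variety $Y$ over a number field $E_0$, with $s_0$ given by a morphism $Y\to S_M$. By [Se2, §10.6], there is a closed point of $Y$ whose Galois group has the same image in $M(\mathbb Q_3)$ as $\pi_1(Y)$. Enlarging $E_0$, we take this point rational. Let $b_0\in S_M$ be its image.

The point $b_0$ is Hodge generic. Indeed, by Lemma 3.1.1 a Hodge tensor at $b_0$ is fixed by a subgroup of finite index of the monodromy group of $Y_{\mathbb C}$. By the theorem of the fixed part, it remains a Hodge tensor at $s_0$.

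Choose a place of $E$ centred at the closed point, with residue field $E_0$. Extend it to a place $\wp$ of $\bar E$ that is the identity on $\bar{\mathbb Q}$. Its decomposition group maps onto $\Gamma_{E_0}$.

For $s,s'\in\Sigma'$, the smallest special subvariety through $(s_0,s,s')$ is defined over $\bar{\mathbb Q}$ and is finite over $S_M$. So $\wp s$ and $\wp s'$ are defined, and $(b_0,\wp s,\wp s')$ is a Hodge generic point of the same special subvariety.

It follows that $\wp$ maps $\Sigma'$ injectively into the hybrid orbit of $b_0$. It also follows that $s$ and $s'$ are $B$-isogenous whenever $\wp s$ and $\wp s'$ are. Apply Section 8.1 to the specialised points, and lift the Galois elements to the decomposition group. This proves Theorem 2.2. ∎

### 8.3. Proof of Theorem 1.2

We no longer assume anything about real ranks.

**Proposition 8.3.1.** *Let $Z\subset S$ be irreducible of positive dimension, with $Z\cap\Sigma(H)$ Zariski dense. Then the weakly special subvarieties of positive dimension contained in $Z$ are Zariski dense in $Z$.*

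*Proof.* The map from $S$ to the Shimura variety of $G^F$ is finite, and the components of preimages of weakly special subvarieties are weakly special. So we may assume the rank condition of Section 2.

Suppose that the subvarieties in question lie in a proper closed subset $Z'\subset Z$. Choose a finitely generated field $E$ over which $S$, $Z$ and $Z'$ are defined. Apply Theorem 2.2 to the infinite set $\Sigma(H)\cap(Z\smallsetminus Z')$. The conjugates of the resulting points $s_i$ lie in $Z\smallsetminus Z'$.

Let $\mathcal F\subset X^+$ be a semialgebraic fundamental set formed of finitely many rational translates of a Siegel set. The restriction of $\pi$ to $\mathcal F$ is definable in $\mathbb R_{\rm an,exp}$ [KUY].

Let $x,x'\in\mathcal F$, and let $a\colon V_x\to V_{x'}$ be a rational isometry with denominator at most $B$. We claim that its height is $\prec B$. By [O2, Thm. 1.2] and its correction, the Hodge metrics at the points of $\mathcal F$ lie in finitely many rational translates of a Siegel set $\mathfrak S$ for $\mathrm{GL}(V)$. The map $a$ carries one of these metrics to another, and has determinant $\pm1$. By [O2, Thm. 1.1], a rational element of $\mathfrak S\mathfrak S^{-1}$ has height polynomially bounded in its determinant and its denominators. This proves the claim.

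Consider the definable family, with parameter $x\in\mathcal F$,
$$Y_x=\{(a,x')\in\mathrm{GL}(V_{\mathbb R})\times\mathcal F\ :\ axa^{-1}=x',\ \pi(x')\in Z\smallsetminus Z'\}.$$
For $x$ above $s_i$, the set $Y_x$ has at least $B_i$ points with distinct $x'$ and with $a$ rational of height $\prec B_i$.

We use the Pila–Wilkie theorem in the form [HP, Cor. 7.2]. For each $\epsilon>0$ it gives a constant $c_\epsilon$, independent of $x$, with the following property. If points of $Y_x$ with $a$ rational of height at most $h$ give more than $c_\epsilon h^\epsilon$ values of $x'$, then $Y_x$ contains a path along which $a$ is semialgebraic and $x'$ is not constant.

For large $i$ we obtain such a path. Then $x'=axa^{-1}$ describes a semialgebraic curve in $\pi^{-1}(Z\smallsetminus Z')$. By the Ax–Lindemann theorem [KUY], every semialgebraic curve in $\pi^{-1}Z$ has an arc whose image lies in a weakly special subvariety of $Z$ of positive dimension. This contradicts the choice of $Z'$. ∎

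We now prove Theorem 1.2 by induction on $\dim Z$, the case of a point being trivial. Replace the ambient variety by the smallest special subvariety containing $Z$, and then pass to the adjoint datum. This does not change the $\mathfrak m_x$. So we may assume that $Z$ is Hodge generic in $S$.

Ullmo's theorem [U, Thm. 4.1] describes Hodge generic subvarieties that satisfy the conclusion of Proposition 8.3.1. At a suitable level there is a decomposition $S=S_1\times S_2$ into Shimura varieties, with $\dim S_1>0$ and $S_2$ possibly a point, such that $Z=S_1\times Z_2$.

For $x=(x_1,x_2)$, the Hodge structure $\mathfrak m_{x_2}$ is a quotient of $\mathfrak m_x$, hence a direct summand. So $Z_2\cap\Sigma(H)$ is Zariski dense in $Z_2$. By induction $Z_2$ is weakly special, and therefore so is $Z$. ∎
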